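\documentclass[11pt,leqno]{amsart}
\usepackage{enumerate,amssymb,amsmath,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tr}{{\mathsf T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\begin{abstract}
Let $H$ be the Schr\"odinger operator of $N$ particles in $\R^d$, $d\geq5$, with moderately smooth interactions that decay faster than $|x|^{-2}$. We make no smallness or spectral assumption, so $H$ and each of its subsystems may have eigenvalues at any of their thresholds. We show that $H$ has finitely many eigenvalues, embedded ones included, and that $e^{-itH}P_{ac}$ maps $L^1$ to $L^\infty$ with norm $O(|t|^{2-\nu/2})$, where $\nu\geq d$ is the least dimension of a scattering channel. The optimal rate $|t|^{-\nu/2}$ holds after an operator of finite rank is subtracted, and no subtraction is needed if no threshold of $H$ is an eigenvalue. If the eigenfunctions belong to $L^{p'}$, the estimate from $L^{p'}$ to $L^p$ holds without loss.
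\end{abstract}

\title[$N$-body operators with threshold singularities]{\textit{Dispersive estimates for $N$-body Schr\"odinger operators with threshold singularities}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $X$ be a Euclidean space of dimension $n$. Let $\{X^a\}_{a\in\cL}$ be a finite family of distinct subspaces that is closed under sums and contains $X^0=\{0\}$ and $X^\top=X$. We write $a\leq b$ if $X^a\subset X^b$, and $X^{a\vee b}=X^a+X^b$. The orthogonal complement of $X^a$ is $X_a$. The projections onto these two spaces are $x^a=\Pi^ax$ and $x_a=\Pi_ax$, and their Laplacians are $\Delta^a$ and $\Delta_a$. Given real-valued potentials $V_c$ on $X^c$, the many-body Schr\"odinger operator and its subsystems are
$$
H=-\Delta+\sum_{c\neq0}V_c(x^c),\qquad H^a=-\Delta^a+\sum_{0<c\leq a}V_c(x^c).
$$
They act on $L^2(X)$ and $L^2(X^a)$, with $H^0=0$ on $\mathbb C$. The main example is
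$$
-\sum_{j=1}^N\frac{\Delta_{x_j}}{2m_j}+\sum_{i<j}V_{ij}(x_i-x_j),\qquad x_j\in\R^d,
$$
with the center of mass removed. There $a$ runs over the partitions of the particles into clusters, and $\dim X_a=d(k-1)$ if $a$ has $k$ clusters. Particles in external potentials fit the same framework.

The thresholds of $H$ are the eigenvalues of the operators $H^a$, $a\neq\top$. Each one opens a scattering channel, in which bound clusters move freely in $X_a$. The slowest spreading takes place in dimension
\begin{equation}\label{eq:nu}
\nu=\min\{\dim X_a:\ a\neq\top,\ H^a\text{ has an eigenvalue}\}.
\end{equation}
For the potentials considered here there is no singular continuous spectrum, \cite{PSS}. Thus the projections onto the absolutely continuous and the pure point subspaces satisfy $P_{ac}+P_{pp}=1$.

For two bodies, $\nu=n$ and the only threshold is zero. If zero is neither an eigenvalue nor a resonance, Journ\'e, Soffer and Sogge \cite{JSS} proved that $\|e^{-itH}P_{ac}\|_{L^1\to L^\infty}\les|t|^{-n/2}$, and Yajima \cite{Yaj} showed that the wave operators are bounded on every $L^p$. When $n\geq5$ there are no resonances, but a zero energy eigenvalue slows the decay to $|t|^{2-n/2}$. This is due to Jensen \cite{Jen} in weighted spaces and to Goldberg and Green \cite{GGodd,GGeven} from $L^1$ to $L^\infty$. In \cite{GG}, Goldberg and Green showed that the wave operators are then bounded for $1\leq p<\frac n2$, and for $p<n$ or $p<\infty$ under moment conditions on the eigenfunctions. The low energy classification was completed by Cheng, Miao and Yao \cite{CMY}. Through the intertwining identity, such bounds give the $L^{p'}\to L^p$ dispersive estimate at the free rate.

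The threshold results above rest on an expansion of the resolvent at zero. With more bodies there are many thresholds, most of them embedded in the continuous spectrum, and a singular threshold of one subsystem affects every larger subsystem. Asymptotic completeness holds regardless, \cite{SS,DG}, but it gives no rate of decay. Global smoothing and Strichartz estimates are known for small interactions, \cite{IO,Hong}, and the problem of removing the smallness is raised in \cite{Zhao}. Skibsted and Wang \cite{SW} obtain resolvent expansions at two-cluster thresholds. We know of no published global $L^1\to L^\infty$ estimate for three or more bodies that allows threshold singularities.

Even the number of eigenvalues is a delicate matter. Three particles in $\R^3$ with resonant pairs can have infinitely many, which is the Efimov effect, \cite{Yaf}. Finiteness below the lowest threshold is known in a number of situations, under hypotheses on $N$ or on the subsystems, see \cite{BB,BBV} and the references there.

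Our main result settles both questions for every $N$ in dimensions five and higher, with no spectral assumption. The condition on the dimension is
\begin{equation}\label{eq:dim}
\dim X^b-\dim X^a\geq5\quad\text{whenever }a<b.
\end{equation}
For particles in $\R^d$ it says that $d\geq5$. It implies $5\leq\nu\leq n$.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:dim}, and assume that for some $\beta>2$ and every $c$,
\begin{equation}\label{eq:V}
|\partial^\alpha V_c(y)|\leq C_\alpha\la y\ra^{-\beta-|\alpha|},\qquad|\alpha|\leq\tfrac12\dim X^c+1.
\end{equation}
Then the following hold, the estimates being for $|t|\geq1$.
\begin{enumerate}[i)]
\item $H$ has finitely many eigenvalues, counted with multiplicity, and its eigenfunctions are bounded. The number of eigenvalues has a bound that depends only on the subspaces, on $\beta$ and on the $C_\alpha$.
\item $\|e^{-itH}P_{ac}\|_{L^1\to L^\infty}\les|t|^{2-\frac\nu2}$.
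\item If $f,g\in L^1\cap L^2$ are orthogonal to all eigenfunctions, then
$$
|\la e^{-itH}f,g\ra|\les|t|^{-\frac\nu2}\|f\|_1\|g\|_1.
$$
Moreover, there are operators $F_t$ of rank at most $2\rank P_{pp}$ such that $\|e^{-itH}P_{ac}-F_t\|_{L^1\to L^\infty}\les|t|^{-\frac\nu2}$.
\item If $2\leq p\leq\infty$ and all eigenfunctions of $H$ belong to $L^{p'}$, then
$$
\|e^{-itH}P_{ac}\|_{L^{p'}\to L^p}\les|t|^{-\nu(\frac12-\frac1p)}.
$$
This holds for all such $p$ if no threshold is an eigenvalue of $H$.
\end{enumerate}
\end{theorem}

For $0<|t|\leq1$ the $L^1\to L^\infty$ norm is $O(|t|^{-n/2})$. Note that the last statement in iv) still allows every proper subsystem to have threshold eigenvalues. For two bodies and a rapidly decaying potential, a zero energy eigenfunction is $O(\la x\ra^{2-n})$, and the moment conditions of \cite{GG} gain one or two more powers. Part iv) then gives the ranges $p<\frac n2$, $p<n$ and $p<\infty$ that follow from \cite{GG}.

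The rate $|t|^{-\nu/2}$ in iv) with $p=\infty$ cannot be improved for any $H$, and the rate in ii) is attained for every $N$, see Proposition~\ref{prop:sharp}. The theorem is false in lower dimensions. Part i) fails for $d=3$ by the Efimov effect, and part iii) fails for $d=3,4$ when two bodies have a resonance, \cite{JK,EGG}. Part i) also fails for $\beta=2$, because $-\Delta-C\la x\ra^{-2}$ has infinitely many eigenvalues when $C$ is large. Some smoothness is necessary by \cite{GV}. We prove no $L^p$ bounds for the many-body wave operators.

The proof uses no resolvent expansion. It is built on the norm
\begin{equation}\label{eq:Z}
\|g\|_Z=\sup_{S>0}\,(\det S)^{\frac14}\,\|E_Sg\|_\infty ,
\end{equation}
where $S$ ranges over the positive definite matrices on $X$ and $E_S$ is the Fourier multiplier with symbol $e^{-iS\xi\cdot\xi}$. This norm scales like the $L^2$ norm, but the free Schr\"odinger flow behaves in it as the heat flow does in $L^2$. In particular, a potential multiplied on either side by the free flow between two clusters has norm $O(t^{-d/4})$ if it decays rapidly. This is integrable exactly when $d\geq5$. The only thing one needs to know about the motion inside the clusters is that it is bounded in the same norm. We prove such a bound by induction on the subsystems. At each step a connected kernel equation reduces the problem to finitely many matrix elements of the propagator, and these are bounded by unitarity. Decay then follows from a quadratic inequality for the same matrix elements.

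Several ingredients come from earlier work. The connected kernel equation is that of Weinberg and van Winter, \cite{Wei,vW}. Conjugating a potential with integrable Fourier transform by the free flow goes back to \cite{JSS}, see also \cite{CGNR}. Pairing two Duhamel integrals to obtain compactness in dimensions five and higher appears in Tao's work \cite{Tao} on nonlinear equations. Soffer and Wu \cite{SWu} derive local decay for two bodies from compactness rather than from the resolvent.

In Section~\ref{sec:sub} we state two key estimates and use them to bound the evolution of the subsystems. In Section~\ref{sec:decay} we treat the full system and prove Theorem~\ref{thm:main}. The key estimates are proved in Section~\ref{sec:int}. Section~\ref{sec:sharp} contains the uniform bound in part i) and the lower bounds.

\section{The subsystems}\label{sec:sub}

We write $(u,v)=\int uv\,dx$, with no complex conjugate, and $B^\tr$ for the transpose of an operator. The operators $E_S$, $e^{-itH}$ and $P_{ac}$ are equal to their transposes. Numbers are identified with multiples of the identity matrix, so that $E_t=e^{it\Delta}$.

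To keep track of $\nu$ we use a weighted form of \eqref{eq:Z}. If $S>0$ has eigenvalues $\mu_1\geq\dots\geq\mu_n$ and $\tau\geq0$, put
\begin{equation}\label{eq:omega}
\omega_\tau(S)=\frac{(\det S)^{1/4}}{\prod_{j=1}^\nu(1+\tau+\mu_j)^{1/4}},\qquad
\|g\|_{(\tau)}=\sup_{S>0}\omega_\tau(S)\|E_Sg\|_\infty .
\end{equation}
These norms are defined for $g\in L^2(X)$ and may be infinite. Each is a supremum of moduli of bounded linear functionals on $L^2$, so Minkowski's inequality applies to $L^2$-valued sums and integrals. The corresponding operator norms are written $\|\cdot\|_{(\tau)\to(s)}$. One should think of $\tau$ as the time that remains before the solution is observed.

Let $W(y,\eta)g(x)=e^{i\eta\cdot x}g(x-y)$. We denote by $\cM=\cM(X)$ the Banach algebra of operators $B=\int W\,d\mu$, where $\mu$ is a finite complex measure on $X\times X$ and $\|B\|_\cM$ is its total variation. The unit ball of $\cM$ is weakly closed, transposition is an isometry, and $\|Bg\|_p\leq\|B\|_\cM\|g\|_p$ for all $p$. Multiplication by a function with integrable Fourier transform belongs to $\cM$. The operators with Schwartz kernels are exactly those for which $\mu$ has a Schwartz density. If $B\in\cM(X^b)$, then $B\otimes1\in\cM(X)$ has the same norm. Up to a constant of modulus one,
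\begin{equation}\label{eq:conj}
E_SW(y,\eta)E_{-S}=W(y+2S\eta,\eta),
\end{equation}
so conjugation by $E_S$ is also an isometry of $\cM$.

Fix $1<\rho<\min(\frac\beta2,\frac54)$ and let $\kappa(t)=(1+t)^{-\rho}$. This function is decreasing and integrable on $[0,\infty)$, and $\kappa*\kappa\les\kappa$.

\begin{lemma}\label{lem:key}
Let $t,\tau\geq0$ and $0<\theta\leq1$, and let $M\geq0$ be a symmetric matrix.
\begin{enumerate}[i)]
\item $\|B\|_{(\tau)\to(\tau)}\leq\|B\|_\cM$ and $\|E_M\|_{(\tau)\to(\tau)}\leq1$.
\item For every $b\in\cL$,
$$
\|E_{\theta t\Pi_b}\|_{(\tau+t)\to(\tau)}\leq C_\theta\la t\ra^{\frac14(\nu-\dim X_b)_+}.
$$
\item Each $V_c$ belongs to $\cM$. If $c\not\leq a$ and $M\geq t\Pi_a$, then
$$
\|E_MV_c\|_{(\tau)\to(\tau)}\les\kappa(t),\qquad\|V_cE_M\|_{(\tau)\to(\tau)}\les\kappa(t)+\kappa(\tau).
$$
\end{enumerate}
\end{lemma}

Now fix $b\neq0$. We consider families of operators on $L^2(X^b)$ indexed by $t\geq0$, with the convolution $(Y*Y')(t)=\int_0^tY(t-s)Y'(s)\,ds$. For $a<b$ let
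$$
I_a=\sum_{c\leq b,\ c\not\leq a}V_c,\qquad U(t)=e^{-itH^b},\qquad U_a(t)=e^{-it(H^b-I_a)}.
$$
By downward recursion there are integers $\gamma_a$, $a<b$, such that
\begin{equation}\label{eq:mob}
\sum_{a:\ e\leq a<b}\gamma_a=1\quad\text{for every }e<b.
\end{equation}
Put
$$
Q_0=\sum_{a<b}\gamma_aU_a,\qquad K_0=-i\sum_{a<b}\gamma_aU_aI_a.
$$
Summing the Duhamel formulas $U=U_a-i(U_aI_a)*U$ with the coefficients $\gamma_a$ gives $U=Q_0+K_0*U$. We iterate once and obtain
\begin{equation}\label{eq:wvw}
U=Q+K*U,\qquad Q=Q_0+K_0*Q_0,\qquad K=K_0*K_0.
\end{equation}

Call a family $Y$ \emph{tame} if $Y$ and $Y^\tr$ are strongly continuous and $\|e^{-it\Delta^b}Y(t)\|_\cM$ is locally bounded in $t$. By \eqref{eq:conj}, tame families are closed under convolution and transposition. If $Y_0$ and $Y_1$ are tame, the Volterra equation $Y=Y_0+Y_1*Y$ has a unique strongly continuous solution. It is given by the Neumann series and is tame. In particular $U$, $U_a$, $Q$ and $K$ are tame.

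The reason for the choice \eqref{eq:mob} is that $K$ is close to a family of finite rank on bounded time intervals.

\begin{lemma}\label{lem:compact}
Let $R,\eps>0$. There are an orthogonal projection $\Phi$ onto the span of finitely many Hermite functions on $X^b$, and a continuous family $A(t)=\Phi A(t)\Phi$ supported in $(0,R)$, such that
$$
\int_0^R\big\|e^{-it\Delta^b}\big(K(t)-A(t)\big)\big\|_\cM\,dt<\eps.
$$
\end{lemma}

The proofs of Lemmas~\ref{lem:key} and~\ref{lem:compact} are postponed to Section~\ref{sec:int}. Our goal in this section is to show, for $b\neq\top$, that
\begin{equation}\label{eq:goal}
\sup_{t,\tau\geq0}\big\|e^{-itH^b}\otimes e^{i\theta t\Delta_b}\big\|_{(\tau+t)\to(\tau)}<\infty\quad\text{for each }0<\theta\leq1.
\end{equation}
The parameter $\theta$ lets us reserve part of the free motion for use in Lemma~\ref{lem:key} iii). With $\theta$ fixed, define for $0\leq s\leq\tau$
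$$
|Y|(s,\tau)=\big\|Y(\tau-s)\otimes e^{i\theta(\tau-s)\Delta_b}\big\|_{(\tau)\to(s)}.
$$
Then
\begin{equation}\label{eq:comp}
|Y*Y'|(s,\tau)\leq\int_s^\tau|Y|(s,r)\,|Y'|(r,\tau)\,dr,
\end{equation}
where the integrand will always be replaced by a measurable majorant. Part i) of Lemma~\ref{lem:key}, together with part ii) for the subspace $X_0=X$, gives
\begin{equation}\label{eq:local}
|Y|(s,\tau)+|Y^\tr|(s,\tau)\leq C_\theta\big\|e^{-i(\tau-s)\Delta^b}Y(\tau-s)\big\|_\cM.
\end{equation}
So $|Y|$ is locally bounded if $Y$ is tame.

\begin{lemma}\label{lem:volterra}
Suppose that \eqref{eq:goal} holds with $b$ replaced by any $a<b$, and fix $\theta$. Then $|Q|$ and $|Q^\tr|$ are bounded. Moreover, $\Phi$ and $A$ in Lemma~\ref{lem:compact} can be chosen so that $K_1=K-A$ has the following property. If $Y$ and $Y_0$ are tame, and
$$
Y=Y_0+K_1*Y\qquad\text{or}\qquad Y=Y_0+Y*K_1^\tr,
$$
then $\sup|Y|\les\sup|Y_0|$.
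\end{lemma}

\begin{proof}
For $a<b$ we factor
$$
U_a(t)\otimes e^{i\theta t\Delta_b}=Y_a(t)E_M=E_MY_a(t),\qquad Y_a(t)=e^{-itH^a}\otimes e^{i\theta t\Delta_a/2},
$$
where $M=t(\Pi^b-\Pi^a)+\theta t\Pi_b-\frac12\theta t\Pi_a\geq\frac12\theta t\Pi_a$. Take $t=\tau-s$. By hypothesis $\|Y_a(t)\|_{(\tau)\to(s)}\les1$, and hence $|Q_0|\les1$. For each $V_c$ that occurs in $I_a$, apply Lemma~\ref{lem:key} iii) to $E_MV_c$ in the norm $(\tau)$ and to $V_cE_M$ in the norm $(s)$. This gives
$$
|K_0|(s,\tau)\les\kappa(\tau-s),\qquad|K_0^\tr|(s,\tau)\les\kappa(\tau-s)+\kappa(s).
$$
By \eqref{eq:comp}, both $|Q|$ and $|Q^\tr|=|Q_0+Q_0*K_0^\tr|$ are bounded. Since $\kappa(r)\leq\kappa(s)$ for $r\geq s$, we also have
$$
\int_s^\tau\big(\kappa(r-s)+\kappa(s)\big)\big(\kappa(\tau-r)+\kappa(r)\big)\,dr\les\kappa(\tau-s)+\kappa(s).
$$
Therefore, for some constant $C_1$,
$$
|K|(s,\tau)\leq C_1\kappa(\tau-s),\qquad|K^\tr|(s,\tau)\leq C_1\kappa(\tau-s)+C_1\kappa(s).
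$$
Choose $R$ with $C_1\int_R^\infty\kappa\leq\frac14$, and apply Lemma~\ref{lem:compact} with $\eps=(4C_\theta)^{-1}$. Using \eqref{eq:local} when $\tau-s\leq R$, we find a function $k\geq0$ with $\int_0^\infty k\leq\frac12$ and
$$
|K_1|(s,\tau)\leq k(\tau-s),\qquad|K_1^\tr|(s,\tau)\leq k(\tau-s)+C_1\kappa(s).
$$

Let $y_0=\sup|Y_0|$. For the first equation, fix $\tau$. The number $y=\sup_{s\leq\tau}|Y|(s,\tau)$ is finite, and \eqref{eq:comp} gives $y\leq y_0+\frac12y$. For the second equation, fix $s$ and let $y(\tau)=\sup_{s\leq r\leq\tau}|Y|(s,r)$, which is finite and nondecreasing. Now \eqref{eq:comp} gives
$$
y(\tau)\leq y_0+\tfrac12y(\tau)+C_1\int_s^\tau\kappa(r)y(r)\,dr.
$$
Gronwall's inequality yields $y(\tau)\leq2y_0\exp(2C_1\|\kappa\|_1)$.
\end{proof}

Each $H^b$ is itself a many-body operator that satisfies \eqref{eq:dim} and \eqref{eq:V}. We prove Theorem~\ref{thm:main} by induction on the cardinality of $\cL$. We may therefore assume from now on that part iii) holds for every $H^b$ with $0<b<\top$. In the two-body case there is nothing to assume.

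\begin{prop}\label{prop:sub}
The bound \eqref{eq:goal} holds for every $b\neq\top$.
\end{prop}

\begin{proof}
For $b=0$ this is Lemma~\ref{lem:key} ii). Let $b\neq0$ and suppose that the bound holds for all $a<b$. Fix $\theta$, take $\Phi$, $A$ and $K_1$ from Lemma~\ref{lem:volterra}, and put $\ell=\dim X_b$. We claim that
\begin{equation}\label{eq:matrix}
\|\Phi U(t)\Phi\|_{L^2\to L^2}\les\la t\ra^{-\frac14(\nu-\ell)_+}.
\end{equation}
If $\ell\geq\nu$, this is unitarity. If $\ell<\nu$, then $H^b$ has no eigenvalues by \eqref{eq:nu}. The number \eqref{eq:nu} for $H^b$ is at least $\nu-\ell$, because $\dim X^b-\dim X^a=\dim X_a-\ell$. So \eqref{eq:matrix} follows from part iii) of the theorem for $H^b$.

The family $D=A*(U\Phi)=A*(\Phi U\Phi)$ also obeys \eqref{eq:matrix}, since $A$ has compact support. Its values lie in a fixed finite-dimensional subspace of $\cM$, so the same bound holds for $\|D(t)\|_\cM$. By Lemma~\ref{lem:key} i) and ii), $|D|$ is bounded. From \eqref{eq:wvw},
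$$
U\Phi=(Q\Phi+D)+K_1*(U\Phi).
$$
Lemma~\ref{lem:volterra} shows that $|U\Phi|$ is bounded. The transpose of \eqref{eq:wvw} is
$$
U=\big(Q^\tr+(U\Phi)*A^\tr\big)+U*K_1^\tr.
$$
By \eqref{eq:local}, $|A^\tr|(r,\tau)$ is bounded, and it vanishes for $\tau-r>R$. Hence $|(U\Phi)*A^\tr|$ is bounded. A second use of Lemma~\ref{lem:volterra} shows that $|U|$ is bounded, which is \eqref{eq:goal}.
\end{proof}

\section{Eigenvalues and time decay}\label{sec:decay}

We now take $b=\top$ and $\theta=1$, so that $U(t)=e^{-itH}$. By Proposition~\ref{prop:sub} we may apply Lemma~\ref{lem:volterra}. We fix the resulting $\Phi$, $A$ and $K_1$, and let $\varphi_1,\dots,\varphi_m$ be the Hermite functions that span the range of $\Phi$.

For $u\in L^2$ define
$$
\|u\|_*=\sup\{|(u,g)|:\ g\in L^2,\ \|g\|_Z\leq1\},\qquad[u]=\|e^{-i\Delta}u\|_1.
$$
Every Schwartz function has $[u]<\infty$. Since $e^{-i\Delta}U(1)\in\cM$, we also have $[U(1)f]\les\|f\|_1$.

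\begin{lemma}\label{lem:pair}
For $u,v\in L^2$ we have $\|u\|_Z\leq\|u\|_*\leq[u]$, and
\begin{equation}\label{eq:pair}
|(u,v)|\leq\|u\|_*\|v\|_*.
\end{equation}
\end{lemma}

\begin{proof}
The inequality $\|u\|_*\leq[u]$ follows from
\begin{equation}\label{eq:E1}
|(u,g)|=|(E_{-1}u,E_1g)|\leq[u]\,\|E_1g\|_\infty.
\end{equation}
Let $f\in L^1\cap L^2$ and $S,S_1>0$. The kernel of $E_{S+S_1}$ is bounded by
$$
\det(S+S_1)^{-\frac12}\leq(\det S)^{-\frac14}(\det S_1)^{-\frac14},
$$
so $\|E_Sf\|_Z\leq(\det S)^{-1/4}\|f\|_1$. Therefore
$$
|(E_Su,f)|=|(u,E_Sf)|\leq(\det S)^{-\frac14}\|u\|_*\|f\|_1,
$$
which says that $\|u\|_Z\leq\|u\|_*$. Finally, $|(u,v)|\leq\|u\|_*\|v\|_Z\leq\|u\|_*\|v\|_*$.
\end{proof}

\begin{lemma}\label{lem:rep}
There are tame families $G$ and $J$ such that $U=G+J*U$ and
\begin{equation}\label{eq:GJ}
\|G(t)h\|_*\les\la t\ra^{-\frac\nu4}[h],\qquad\|J(t)h\|_*\les\la t\ra^{-\frac\nu4}\|\Phi h\|_2.
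\end{equation}
\end{lemma}

\begin{proof}
Let $G$ and $J$ solve $G=Q+K_1*G$ and $J=A+K_1*J$. Both $U$ and $G+J*U$ solve $Y=Q+A*U+K_1*Y$, so they are equal. The transposed equations are
$$
G^\tr=Q^\tr+G^\tr*K_1^\tr,\qquad J^\tr=A^\tr+J^\tr*K_1^\tr.
$$
By Lemma~\ref{lem:volterra}, $\|G(t)^\tr\|_{(t)\to(0)}$ and $\|J(t)^\tr\|_{(t)\to(0)}$ are bounded in $t$. Directly from \eqref{eq:omega}, we have $\|E_1g\|_\infty\les\|g\|_{(0)}$ and $\|g\|_{(t)}\leq(1+t)^{-\nu/4}\|g\|_Z$. Using \eqref{eq:E1},
$$
|(G(t)h,g)|\les[h]\,\|G(t)^\tr g\|_{(0)}\les\la t\ra^{-\frac\nu4}[h]\,\|g\|_Z.
$$
The same bound holds for $J$. The Neumann series shows that $J(t)=J(t)\Phi$, and $[\Phi h]\les\|\Phi h\|_2$.
\end{proof}

As $\nu\geq5$, the function $\la t\ra^{-\nu/4}$ is integrable. We first use this to control the point spectrum.

\begin{prop}\label{prop:eig}
If $\psi\in L^2$ and $H\psi=\lambda\psi$, then
\begin{equation}\label{eq:eig}
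(\psi,g)=\int_0^\infty e^{is\lambda}\,(J(s)\psi,g)\,ds\qquad\text{whenever }\|g\|_Z<\infty,
\end{equation}
and $\|\psi\|_*+\|\psi\|_\infty\les\|\Phi\psi\|_2$. The projection $P_{pp}$ has finite rank.
\end{prop}

\begin{proof}
Let $P_\lambda$ be the projection onto the eigenspace, and let $\phi$ be a Schwartz function. By the spectral theorem, $T^{-1}\int_0^Te^{it\lambda}U(t)\phi\,dt\to P_\lambda\phi$ in $L^2$. Apply this average to $U\phi=G\phi+J*U\phi$ and pair with $g$. By \eqref{eq:GJ}, the contribution of $G$ tends to zero. The contribution of $J$ is
$$
\int_0^Te^{is\lambda}\Big(J(s)\,\frac1T\int_0^{T-s}e^{ir\lambda}U(r)\phi\,dr,\ g\Big)\,ds.
$$
By \eqref{eq:GJ} and dominated convergence we obtain \eqref{eq:eig} for $\psi=P_\lambda\phi$. Such functions are dense in the eigenspace, and both sides of \eqref{eq:eig} are continuous in $\psi\in L^2$. This proves \eqref{eq:eig}.

It follows that $\|\psi\|_*\leq C_2\|\Phi\psi\|_2$, with $C_2$ independent of $\lambda$ and $\psi$. Since $U(1)=BE_1$ with $B\in\cM$,
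$$
\|\psi\|_\infty=\|U(1)\psi\|_\infty\les\|E_1\psi\|_\infty\leq\|\psi\|_Z\leq\|\psi\|_*.
$$
As $H$ is real, the range of $P_{pp}$ has an orthonormal basis of real eigenfunctions $\psi_j$. By \eqref{eq:pair},
$$
1=(\psi_j,\psi_j)\leq\|\psi_j\|_*^2\leq C_2^2\|\Phi\psi_j\|_2^2.
$$
Summing over $j$ and using Bessel's inequality gives
\begin{equation}\label{eq:count}
\rank P_{pp}\leq C_2^2\rank\Phi.\qedhere
\end{equation}
\end{proof}

The next estimate contains half of the decay. The other half will come from \eqref{eq:pair}.

\begin{prop}\label{prop:half}
Let $h\in L^2$ and $[h]<\infty$. Then for $t\geq0$,
$$
\|U(t)P_{ac}h\|_*\les\la t\ra^{-\sigma}[h],
$$
where $\sigma=\frac\nu4-1$ in general and $\sigma=\frac\nu4$ if $P_{pp}h=0$.
\end{prop}

\begin{proof}
By \eqref{eq:eig}, $U(t)P_{pp}h=\int_0^\infty J(s)U(t-s)P_{pp}h\,ds$ when both sides are paired with a function of finite $Z$ norm. Subtracting this from $U=G+J*U$ gives, in the same sense,
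\begin{multline*}
U(t)P_{ac}h=G(t)h+\int_0^tJ(t-s)U(s)P_{ac}h\,ds\\-\int_t^\infty J(s)U(t-s)P_{pp}h\,ds.
\end{multline*}
We have $\|P_{pp}h\|_2\les[h]$, because $|(\psi_j,h)|\leq\|\psi_j\|_*[h]$. So the last term has norm $O(\la t\ra^{1-\nu/4}[h])$, and it vanishes if $P_{pp}h=0$. Writing $u(t)=\|U(t)P_{ac}h\|_*$, we conclude that
\begin{equation}\label{eq:apriori}
u(t)\les\la t\ra^{-\sigma}[h]+\int_0^t\la t-s\ra^{-\frac\nu4}\|\Phi U(s)P_{ac}h\|_2\,ds.
\end{equation}

We first extract decay without a rate. Put $F(t)=\|\Phi U(t)P_{ac}\Phi\|_{L^2\to L^2}$ and
$$
\delta(t)=\la t\ra^{1-\frac\nu4}+\int_0^t\la t-s\ra^{-\frac\nu4}F(s)\,ds.
$$
Since $F\leq1$, the function $\delta$ is bounded. By \eqref{eq:apriori} with $h=\varphi_i$, we have $\|U(t)P_{ac}\varphi_i\|_*\les\delta(t)$. Moreover
$$
(\varphi_i,U(t+t')P_{ac}h)=(U(t)P_{ac}\varphi_i,\,U(t')P_{ac}h).
$$
Thus \eqref{eq:pair} gives, for $t,t'\geq0$,
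\begin{equation}\label{eq:square}
\|\Phi U(t+t')P_{ac}h\|_2\les\delta(t)u(t'),\qquad F(t+t')\les\delta(t)\delta(t').
\end{equation}
The spectral measures of the $P_{ac}\varphi_i$ have no atoms, so $T^{-1}\int_0^TF\to0$ by Wiener's theorem. Then $T^{-1}\int_0^T\delta\to0$ as well, and $\inf\delta=0$. By \eqref{eq:square}, $\limsup_{t\to\infty}F(t)\les\inf\delta=0$. It follows that $\delta(t)\to0$ as $t\to\infty$.

Now we obtain the rate. The same pairing gives $\|\Phi U(s)P_{ac}h\|_2\les\delta(s)\|h\|_*\les[h]$, so $u\les[h]$ by \eqref{eq:apriori}. In particular $u^*(T)=\sup_{t\leq T}\la t\ra^\sigma u(t)$ is finite. Let $L\geq1$ and $\delta_L=\sup_{s\geq L}\delta(s/2)$. For $L\leq s\leq T$, use \eqref{eq:square} with $t=t'=s/2$ to get
$$
\|\Phi U(s)P_{ac}h\|_2\les\delta_L\,u^*(T)\la s\ra^{-\sigma}.
$$
For $s\leq L$ use the bound $[h]$. Since $0<\sigma\leq\frac\nu4$ and $\frac\nu4>1$,
$$
\int_0^t\la t-s\ra^{-\frac\nu4}\la s\ra^{-\sigma}\,ds\les\la t\ra^{-\sigma}.
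$$
Hence \eqref{eq:apriori} yields $u^*(T)\leq C_L[h]+C\delta_Lu^*(T)$, with $C$ independent of $L$, $T$ and $h$. Choose $L$ so that $C\delta_L\leq\frac12$, and let $T\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part i) is Proposition~\ref{prop:eig}, apart from the uniformity of the bound, which is shown in Section~\ref{sec:sharp}.

By complex conjugation it suffices to consider positive times. Since $U$ is tame, $\|U(t)\|_{L^1\to L^\infty}\les t^{-n/2}$ for $0<t\leq2$. Also $\|U(t)P_{pp}\|_{L^1\to L^\infty}\les1$, because the eigenfunctions are bounded. For larger times let $f,g\in L^1\cap L^2$ and $t\geq0$. By \eqref{eq:pair} and Proposition~\ref{prop:half},
\begin{align*}
|(U(2t+2)P_{ac}f,g)|&\leq\|U(t)P_{ac}U(1)f\|_*\,\|U(t)P_{ac}U(1)g\|_*\\
&\les\la t\ra^{-2\sigma}\|f\|_1\|g\|_1.
\end{align*}
With $\sigma=\frac\nu4-1$ this is ii). If $P_{pp}f=P_{pp}g=0$ we may take $\sigma=\frac\nu4$, which gives the first claim of iii) and closes the induction.

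Choose Schwartz functions $\chi_j$ with $(\chi_i,\psi_j)=\delta_{ij}$, and put
$$
\Theta f=f-\sum_j(f,\psi_j)\chi_j.
$$
This operator is bounded on $L^2$, and also on $L^1$ since $\psi_j\in L^\infty$. It satisfies $P_{ac}\Theta=\Theta$ and $\Theta P_{ac}=P_{ac}$. By the first claim of iii),
$$
\|\Theta^\tr U(t)\Theta\|_{L^1\to L^\infty}\les t^{-\frac\nu2},\qquad t\geq1.
$$
The operator
$$
F_t=U(t)P_{ac}-\Theta^\tr U(t)\Theta=(1-\Theta^\tr)U(t)P_{ac}+\Theta^\tr U(t)P_{ac}(1-\Theta)
$$
has rank at most $2\rank P_{pp}$. This completes iii).

Interpolation with the $L^2$ bound gives $\|\Theta^\tr U(t)\Theta\|_{L^{p'}\to L^p}\les t^{-\nu(\frac12-\frac1p)}$. If the $\psi_j$ belong to $L^{p'}$, then they also belong to $L^p$, and $P_{ac}$ is bounded on both spaces. The estimate in iv) now follows from
$$
U(t)P_{ac}=P_{ac}\,\Theta^\tr U(t)\Theta\,P_{ac}.
$$
Finally, Froese and Herbst \cite{FH} proved that if $H\psi=\lambda\psi$ and $\lambda$ is not a threshold, then $e^{\alpha|x|}\psi\in L^2$ for some $\alpha>0$. Such an eigenfunction lies in $L^1\cap L^2$, which gives the last claim of iv).
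\end{proof}

\section{Integral estimates}\label{sec:int}

\subsection{Proof of Lemma~\ref{lem:key}}

By \eqref{eq:conj},
$$
\|E_SBg\|_\infty=\|(E_SBE_{-S})E_Sg\|_\infty\leq\|B\|_\cM\|E_Sg\|_\infty .
$$
The weight $\omega_\tau(S)$ is an increasing function of each $\mu_j$. So $\omega_\tau(S)\leq\omega_\tau(S+M)$ by the min-max principle. These two facts prove i).

For ii), let $\ell=\dim X_b$ and $M=\theta t\Pi_b$. We must bound the ratio $\omega_\tau(S)/\omega_{\tau+t}(S+M)$. The $j$th smallest eigenvalue of the compression of $S^{-1}$ to $X_b$ is at least $1/\mu_j$. Therefore
$$
\frac{\det(S+M)}{\det S}=\det(1+\theta t\,\Pi_bS^{-1}\Pi_b)\geq\prod_{j=1}^\ell\Big(1+\frac{\theta t}{\mu_j}\Big).
$$
The $j$th largest eigenvalue of $S+M$ is at most $\mu_j+t$, so
$$
\Big(\frac{\omega_\tau(S)}{\omega_{\tau+t}(S+M)}\Big)^4\leq\prod_{j=1}^\ell\Big(1+\frac{\theta t}{\mu_j}\Big)^{-1}\prod_{j=1}^\nu\Big(1+\frac{2t}{1+\mu_j}\Big).
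$$
For $j\leq\min(\ell,\nu)$ the two factors with index $j$ have product at most $2/\theta$. The remaining factors have product at most $(1+2t)^{(\nu-\ell)_+}$. This proves ii).

For iii) we will write the potential as a superposition of quadratic phases, which act on a wave as diverging lenses. Given a matrix $\Lambda\geq0$, let $L_\Lambda$ be multiplication by $e^{i\Lambda x\cdot x/4}$. We use repeatedly that $\det(1+M\Lambda)$ is monotone in each of the nonnegative matrices $M$ and $\Lambda$.

\begin{lemma}\label{lem:lens}
For $M\geq0$ we have $\|E_ML_\Lambda\|_{(\tau)\to(\tau)}\leq\det(1+M\Lambda)^{-1/4}$. If $0\leq M\leq\tau$, then also $\|L_\Lambda E_M\|_{(\tau)\to(\tau)}\les\det(1+M\Lambda)^{-1/4}$.
\end{lemma}

\begin{proof}
For $S>0$, the kernel of $E_S$ is $c_n(\det S)^{-1/2}e^{iS^{-1}(x-y)\cdot(x-y)/4}$. Put $S'=(S^{-1}+\Lambda)^{-1}$, so that
$$
0<S'\leq S,\qquad\det S=\det S'\det(1+S\Lambda).
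$$
Expanding the square in the exponent gives
$$
|E_SL_\Lambda g(x)|=\det(1+S\Lambda)^{-\frac12}\,|E_{S'}g(S'S^{-1}x)|,
$$
first for $g\in L^1\cap L^2$ and then for $g\in L^2$ by density. The denominator in \eqref{eq:omega} is smaller at $S'$ than at $S$, so $\omega_\tau(S)\leq\det(1+S\Lambda)^{1/4}\omega_\tau(S')$. Hence
\begin{equation}\label{eq:lens}
\omega_\tau(S)\|E_SL_\Lambda g\|_\infty\leq\det(1+S\Lambda)^{-\frac14}\,\omega_\tau(S')\|E_{S'}g\|_\infty.
\end{equation}
The first claim follows from \eqref{eq:lens} with $S+M$ in place of $S$, since $\omega_\tau(S)\leq\omega_\tau(S+M)$.

For the second claim, replace $g$ by $E_Mg$ in \eqref{eq:lens}. The right side is then at most $\|g\|_{(\tau)}\,\omega_\tau(S')/\omega_\tau(S'+M)$. As $M\leq\tau$, the denominators in these two weights differ by a factor of at most $2^{\nu/4}$. As $(S')^{-1}\geq\Lambda$,
$$
\frac{\omega_\tau(S')}{\omega_\tau(S'+M)}\leq2^{\frac\nu4}\det\big(1+M(S')^{-1}\big)^{-\frac14}\leq2^{\frac\nu4}\det(1+M\Lambda)^{-\frac14}.\qedhere
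$$
\end{proof}

By \eqref{eq:V} and a dyadic partition of unity,
\begin{equation}\label{eq:dyadic}
V_c(y)=\sum_{j\geq0}2^{-j\beta}v_j(2^{-j}y),
\end{equation}
where the $v_j$ are supported in $|y|\leq2$ and bounded in $C^k$ for an integer $k>\frac12\dim X^c$. The Fourier transforms of $v_j$ and of $e^{-i|y|^2/4}v_j$ are therefore bounded in $L^1$. The $L^1$ norm of the Fourier transform is invariant under dilations. Thus $V_c\in\cM$, and
$$
V_c=\sum_{j\geq0}L_{\Lambda_j}B_j=\sum_{j\geq0}B_jL_{\Lambda_j},\qquad\Lambda_j=4^{-j}\Pi^c,\quad\|B_j\|_\cM\les2^{-j\beta},
$$
where each $B_j$ is a multiplication operator.

Suppose $c\not\leq a$. The rank of $\Pi_a\Pi^c$ is $\dim X^{a\vee c}-\dim X^a$, which is at least $5$ by \eqref{eq:dim}. So for $r\geq0$,
$$
\det(1+r\Pi_a\Lambda_j)^{-\frac14}\les(1+4^{-j}r)^{-\frac54}\leq4^{j\rho}\kappa(r).
$$
Since $2\rho<\beta$, the series $\sum_j2^{-j\beta}4^{j\rho}$ converges. The bound for $E_MV_c$ now follows from the first claim of Lemma~\ref{lem:lens}. For $V_cE_M$, put $r=\min(t,\tau)$ and write $E_M=E_{r\Pi_a}E_{M-r\Pi_a}$. The last factor is a contraction by i). The second claim of Lemma~\ref{lem:lens} gives $\|V_cE_{r\Pi_a}\|_{(\tau)\to(\tau)}\les\kappa(r)\leq\kappa(t)+\kappa(\tau)$. This proves iii). \qed

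\subsection{Proof of Lemma~\ref{lem:compact}}

Here all operators act on $L^2(X^b)$. Let $V_c(t)=e^{-it\Delta^b}V_ce^{it\Delta^b}$, and expand each $U_a$ in its Dyson series. Then $e^{-it\Delta^b}K_0(t)$ is a linear combination of the terms
\begin{equation}\label{eq:dyson}
\int_{t>t_1>\dots>t_{l-1}>0}V_{c_1}(t_1)\cdots V_{c_{l-1}}(t_{l-1})V_{c_l}(0)\,dt_1\cdots dt_{l-1}
\end{equation}
with $l\geq1$ and $c_i\leq b$. Put $e=c_1\vee\dots\vee c_{l-1}$. By \eqref{eq:mob}, the coefficient of \eqref{eq:dyson} is $(-i)^l$ times
$$
\sum_{a:\ e\leq a<b,\ c_l\not\leq a}\gamma_a=\mathbf 1_{e<b}-\mathbf 1_{e\vee c_l<b}.
$$
It vanishes unless $c_1\vee\dots\vee c_l=b$.

It follows that $e^{-it\Delta^b}K(t)$ is a sum, with coefficients of modulus one, of terms \eqref{eq:dyson} in which
\begin{equation}\label{eq:twice}
c_1\vee\dots\vee c_k=c_{k+1}\vee\dots\vee c_l=b
\end{equation}
for an index $1\leq k<l$. Each pair consisting of $k$ and $(c_1,\dots,c_l)$ occurs at most once. The terms of length $l$ have total norm at most $C^lt^{l-1}/(l-1)!$ in $\cM$. So the series converges in $\cM$, and its sum is continuous in $t$.

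We claim that the measure which represents each term is absolutely continuous. Write each $V_{c_i}$ as a Fourier integral over $\eta_i\in X^{c_i}$, and put $t_l=0$. By \eqref{eq:conj}, the integrand in \eqref{eq:dyson} is represented by the image of an absolutely continuous finite measure on $X^{c_1}\times\dots\times X^{c_l}$ under the linear map
$$
(\eta_1,\dots,\eta_l)\longmapsto\Big(-2\sum_it_i\eta_i,\ \sum_i\eta_i\Big)\in X^b\times X^b.
$$
By \eqref{eq:twice}, this map is onto when $t_1=\dots=t_k=1$ and $t_{k+1}=\dots=t_l=0$. One of its minors of order $2\dim X^b$ is therefore a nonzero polynomial in $t_1,\dots,t_{l-1}$, and the map is onto for almost every choice of these times. Under a surjective linear map the preimage of a null set is null. The claim follows by Fubini's theorem.

We have shown that
$$
e^{-it\Delta^b}K(t)=\int W(y,\eta)f(t,y,\eta)\,dy\,d\eta,\qquad f\in L^1\big((0,R)\times X^b\times X^b\big).
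$$
Choose a smooth compactly supported $f_0$ on this open set with $\|f-f_0\|_1<\eps/2$, and put $A_0(t)=e^{it\Delta^b}\int W(y,\eta)f_0(t,y,\eta)\,dy\,d\eta$. The kernel of $A_0(t)$ is a continuous function of $t$, supported in $(0,R)$, with values in the Schwartz space. Let $\Phi$ be the projection onto the Hermite functions of degree at most $q$. As $q\to\infty$, the kernel of $\Phi A_0(t)\Phi$ converges to that of $A_0(t)$ in the Schwartz topology, uniformly in $t$. Hence $e^{-it\Delta^b}(\Phi A_0(t)\Phi-A_0(t))\to0$ in $\cM$, uniformly on $[0,R]$. Take $A=\Phi A_0\Phi$ with $q$ large. \qed

\section{Uniformity and sharpness}\label{sec:sharp}

We first complete part i) of Theorem~\ref{thm:main}. Let $\mathcal V$ be the set of all families $(V_c)$ that satisfy \eqref{eq:V} with given $\beta$ and $C_\alpha$. Repeat the argument up to \eqref{eq:count} with the number $5$ in place of $\nu$. Since $\dim X_b\geq5$ for all $b\neq\top$, the bound \eqref{eq:matrix} is then just unitarity. So the constants depend on the potentials only through $\beta$, the $C_\alpha$, and the pairs $(\Phi,A)$ taken from Lemma~\ref{lem:compact}.

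By \eqref{eq:dyadic} and Rellich's theorem, $\mathcal V$ is totally bounded in the norm $\sum_c\|V_c\|_\cM$. By \eqref{eq:dyson}, the operator $e^{-it\Delta^b}K(t)\in\cM$ is a Lipschitz function on $\mathcal V$ in this norm, uniformly for $t\leq R$. Thus, for given $b$, $R$ and $\eps$, finitely many pairs $(\Phi,A)$ serve for all of $\mathcal V$. By induction on $b$, all the constants are uniform over $\mathcal V$, and so is the right side of \eqref{eq:count}.

It remains to show that the rates of decay are optimal.

\begin{prop}\label{prop:sharp}
\begin{enumerate}[i)]
\item For every $H$ in Theorem~\ref{thm:main} there is a Schwartz function $\phi$ with $\|e^{-itH}P_{ac}\phi\|_\infty\gtrsim t^{-\nu/2}$ for large $t$.
\item For every $N\geq1$ and $d\geq5$ there is a system of $N$ particles in $\R^d$, in smooth compactly supported external potentials, for which $\nu=d$ and $\|e^{-itH}P_{ac}\|_{L^1\to L^\infty}\gtrsim t^{2-d/2}$ for large $t$.
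\end{enumerate}
\end{prop}

\begin{proof}
For i), let $a$ attain the minimum in \eqref{eq:nu}, and let $H^a\psi=\lambda\psi$ with $\|\psi\|_2=1$. Take $f\in L^2(X_a)$ with $\|f\|_2=1$ and $\hat f\in C_c^\infty$. The channel wave operators exist for short-range potentials, \cite[Chapter 6]{DG}. That is, there is $u=P_{ac}u$ such that
$$
\big\|e^{-itH}u-e^{-it\lambda}\,\psi\otimes e^{it\Delta_a}f\big\|_2\to0\qquad\text{as }t\to\infty.
$$
Let $\Omega_t=\{|x^a|\leq R,\ |x_a|\leq Rt\}$. If $R$ is large, then $\|e^{-itH}u\|_{L^2(\Omega_t)}\geq\frac34$ for all large $t$. Choose a Schwartz function $\phi$ with $\|\phi-u\|_2\leq\frac14$. Then $\|e^{-itH}P_{ac}\phi\|_{L^2(\Omega_t)}\geq\frac12$, while $|\Omega_t|\les t^\nu$.

For ii), let $\psi>0$ be a smooth function on $\R^d$ that equals $|x|^{2-d}$ outside a ball, and put $V=\Delta\psi/\psi$. Then $V\in C_c^\infty$, and $\psi$ is a zero energy eigenfunction of $h=-\Delta+V$ with $\int V\psi\neq0$. In this case the expansion of $e^{-ith}P_{ac}(h)$ in weighted spaces begins with a nonzero term of order $t^{2-d/2}$, \cite{Jen,GGodd,GGeven}. Let the first particle have Hamiltonian $h$. Place each of the others in a well that has a negative eigenvalue, and let $\psi'$ be the product of their ground states, which is a Schwartz function. For the resulting operator $H$ we have $\nu=d$, and
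$$
e^{-itH}P_{ac}(f\otimes\psi')=e^{-it\lambda'}\big(e^{-ith}P_{ac}(h)f\big)\otimes\psi'
$$
for a real number $\lambda'$. The lower bound follows.
\end{proof}

\end{document}
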